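\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\de}{\delta}
\DeclareMathOperator{\supp}{supp}

\title[Sums of affine Cantor sets]{Sums of Affine Cantor Sets with Positive Measure and Empty Interior and a Slope Wiggling Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two affine Cantor sets whose arithmetic sum has positive Lebesgue measure and empty interior. This gives a negative answer to a question of Palis from 1987. The sum has the form $K_1+uK_2$, where $K_1$ and $K_2$ are defined by digit restrictions in two coprime bases. Our method is to show that the slope $u$ can be perturbed so that holes appear throughout the sum while almost all of its measure persists. Along the way, we bound the number of integers with sparse expansions in two large prime bases.
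\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Steinhaus, the sum of two subsets of $\R$ of positive Lebesgue measure contains an interval. A sum of two null sets can also contain an interval, and deciding when this happens is a basic problem in the theory of homoclinic bifurcations \cite{PT}. The simplest sets arising there are the following.

\begin{defn}[Affine Cantor sets]
An \textbf{affine Cantor set} is a compact set $K=\bigcup_{i=1}^n f_i(K)\subset\R$, where $n\ge2$ and the $f_i$ are affine contractions taking the convex hull of $K$ to pairwise disjoint intervals.
\end{defn}

Allowing smooth contractions gives the larger class of regular Cantor sets. Palis \cite{Pa} asked the following question for both classes; see also \cite{PT,Sa}.

\begin{ques}[Palis]\label{palis}
If $K,K'$ are affine Cantor sets, must $K-K'$ either have Lebesgue measure zero or contain an interval?
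\end{ques}

The first alternative holds when $\dim_{\rm H}K+\dim_{\rm H}K'<1$. The second follows from the Newhouse Gap Lemma \cite{Ne} when the product of the thicknesses exceeds $1$. For regular Cantor sets, Sannami \cite{Sa} gave a counterexample, which is not affine, and Moreira and Yoccoz \cite{MY} proved that the dichotomy holds generically.

For affine Cantor sets whose dimensions add to more than $1$, positive measure is known for typical parameters \cite{So,ShS} and under Diophantine conditions on the contraction ratios \cite{JS}. Takahashi \cite{Ta} obtained intervals after a small perturbation. To our knowledge, Question \ref{palis} has remained open; see \cite{LY} for a recent account.

\subsection{\textit{Main results}}

Our first result answers Question \ref{palis}, on taking $K=K_1$ and $K'=-uK_2$.

\begin{thm}[A nowhere dense sum of positive measure]\label{main}
There are affine Cantor sets $K_1,K_2$ such that, for a dense set of $u\in(1,2)$, the set $K_1+uK_2$ has positive Lebesgue measure and empty interior.
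\end{thm}

For the same pair, $K_1+uK_2$ contains an interval for almost every $u\in(1,2)$. Thus Theorem \ref{main} does not contradict the version of Palis's question which concerns only generic pairs.

The proof requires an arithmetic estimate. If $p$ is odd, each integer has a unique \textbf{balanced expansion} $n=\sum c_jp^j$ with $|c_j|<p/2$. Put $w_p(n)=\sum\sqrt{|c_j|}$.

\begin{thm}[Integers which are sparse in two bases]\label{sparse}
Let $\de>0$, and let $p\ne q$ be primes which are sufficiently large in terms of $\de$. There is a constant $C$ such that, for all $w\ge0$,
\[
\#\{n\in\Z: w_p(n)+w_q(n)\le w\}\le C2^{\de w}.
\]
\end{thm}

Senge and Straus \cite{SS} proved that these sets are finite. The quantitative results of Stewart \cite{St} and Schlickewei \cite{Sc} give bounds which grow faster than exponentially in $w$. What we actually use is a version for approximate solutions, Theorem \ref{count}.

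\subsection{\textit{Method of proof}}

The strategy resembles that of McDonald and Taylor \cite{MT}. They prove a ``pin wiggling'' lemma, which says that an interval in an image of $K_1\times K_2$ survives a perturbation of a parameter. They then apply it repeatedly, in shrinking neighborhoods, to impose one constraint after another. Our parameter is the slope $u$. Our sets are necessarily too thin for the Gap Lemma, so persistence is proved by Fourier analysis instead.

Suppose $K_1,K_2$ have small digits in bases $p,q$, and suppose $p^au\approx q^b+\theta$. For $t=x+uy$ we then have
\[
p^at\approx p^ax+q^by+\theta y .
\]
The first two terms on the right are small modulo $1$. Hence a very fine digit of $t$ dictates a coarse digit of $y$, at a location selected by $\theta$. We design $K_2$ so that some values of this digit force a long string of zeros, and we impose many such relations. For a typical $t$ few strings are forced, and $t$ remains in the sum. But every interval contains a $t$ for which all of the strings are forced and which is not in the sum. The main work is to show that these very special slopes do no other damage.

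Several earlier ideas enter. Resonances $p^au\approx q^b$ were used by Nazarov, Peres and Shmerkin \cite{NPS} to produce singular convolutions, and related modular obstructions give nowhere dense radial projections in \cite{Mi}. The contrast between typical and dense behavior underlies the planar self-similar sets of \cite{CJPPS}. Counting digit patterns is the Erd\H{o}s--Kahane argument; see \cite{BC} for its use with small digits in several bases. Lemma \ref{stewart} is Stewart's argument \cite{St}. The Quantitative Subspace Theorem was applied to digit problems in \cite{BE}.

Throughout, $\log$ is taken to base $2$, $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. Constants $C$ may depend on $p$ and $q$ and may change from line to line.

\section{Converting Slope Wiggling into a Counterexample}\label{mech}

In this section we state the wiggling lemma and deduce Theorem \ref{main} from it.

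\subsection{\textit{The measures and the wiggling lemma}}

For a prime $p\ge1000$, let $D_p=\{0,\dots,\lfloor p/20\rfloor\}$.

\begin{lem}[Smooth digits]\label{smooth}
There are an absolute constant $\beta\in(0,1)$ and probability measures $\nu_p$ on $D_p$ such that $|\widehat{\nu_p}(x)|\le2^{-\beta\sqrt c}$ whenever $c\ge1$ and $\|x\|\ge c/2p$.
\end{lem}

\begin{proof}
Convolve the uniform measures on $\{0,\dots,\lfloor p/40m^2\rfloor\}$, $m\ge1$. The Fourier transform of the $m$-th factor is at most $40m^2/c$ in modulus, which is at most $1/2$ if $m^2\le c/80$. This handles $c\ge80$. For $c<80$, the first factor is bounded away from $1$ on $\|x\|\ge1/2p$.
\end{proof}

Put $\de=\beta/100$, and fix distinct primes $p,q\ge1000$ with
\begin{equation}\label{large}
\sum_{c\in\Z}2^{-\de\sqrt{|c|}/4}\le\min(p,q)^{\de/8}.
\end{equation}
Let $\mu$ be the law of a number in $[0,1]$ whose base $p$ digits are independent with law $\nu_p$. For a finite string $\sigma$ of digits from $\{0,\dots,q-1\}$, let $\mu_\sigma$ be the law of a number whose base $q$ expansion is $\sigma$ followed by independent digits with law $\nu_q$.

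Let $M_p(\xi)=2^{-\beta w_p(n)}$, where $n$ is the integer nearest to $\xi$, and define $M_q$ likewise. If $c$ is the balanced digit of $n$ at $p^j$, then $\|\xi/p^{j+1}\|\ge|c|/2p$. Therefore
\[
|\widehat\mu|\le M_p,\qquad|\widehat{\mu_\sigma}|\le C_\sigma M_q.
\]
By \eqref{large}, the integrals of $M_p$ and $M_q$ over $[-R,R]$ are at most $CR^{1/20}$ for $R\ge1$. It follows that
\begin{equation}\label{average}
\int_1^2\int_{|\xi|\ge R}M_p(\xi)M_q(u\xi)\,d\xi\,du\le CR^{-9/10}.
\end{equation}
So for almost every $u\in(1,2)$ and every $\sigma$, the image of $\mu\times\mu_\sigma$ under $(x,y)\mapsto x+uy$ has a continuous density $f_{\sigma,u}$.

\begin{lem}[Slope Wiggling]\label{wiggle}
There are a non-degenerate arc $A\subset\R/\Z$, a constant $g_0>0$, and a set $\U\subset(1,2)$ of full measure, on which all $f_{\sigma,u}$ are defined, with the following property. Let $u_0\in\U$, $k\ge1$, $\theta\in\Z$ and $\eps>0$, and let $\Sigma$ be a finite set of strings. Then there are integers $a,b>1/\eps$ with $k\mid b$, and a set of $u\in\U$ of positive measure, such that
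\begin{enumerate}[(i)]
\item $|u-u_0|<\eps$ and $|p^au-q^b-\theta|<\eps$;
\item $f_{\sigma,u}(t)\ge g_0f_{\sigma,u_0}(t)-\eps$ whenever $\sigma\in\Sigma$ and $p^at-\theta y\in A$ for all $y\in\supp\mu_\sigma$.
\end{enumerate}
\end{lem}

The proof is given in Section \ref{wiggleproof}.

\subsection{\textit{The Cantor sets}}

Let $K_1$ be the set of numbers in $[0,1]$ whose base $p$ digits lie in $D_p$. Fix $\ell\ge1$ and $\alpha$ with $[\alpha,\alpha+2q^{-\ell}]\subset A$. Then fix integers $k\ge10\ell$ and $\Lambda\ge2$ with
\begin{equation}\label{subcrit}
\dim_{\rm H}K_1+\ell/k+1/\Lambda<1,
\end{equation}
and put $Q=q^k$.

A \textbf{block} is a string $e_1\dots e_k$ of base $q$ digits. Its \textbf{head} is $e_1\dots e_{k-\ell}$, and its \textbf{tail} is the number $\sum_{m=1}^\ell e_{k-\ell+m}q^{-m}$. A tail is \textbf{special} if it lies in $[1/2,2/3]$. A block is \textbf{allowed} if the digits of its head lie in $D_q$ and, in case its tail is special, are all zero. Let $K_2$ be the set of numbers in $[0,1]$ whose expansion is a sequence of allowed blocks.

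Both sets lie in $[0,1/19]$, so they are affine Cantor sets, with ratios $1/p$ and $1/Q$. A block with all its digits in $D_q$ is allowed. Let $\Sigma_J$ be the set of strings of $J$ allowed blocks. Then
\[
\Omega_J(u):=\bigcup_{\sigma\in\Sigma_J}\{f_{\sigma,u}>0\}
\]
is a non-empty open subset of $K_1+uK_2$ for every $u\in\U$.

We first check that prescribing tails at random is harmless. Let $\omega=(\omega_j)_{j\ge1}$ be independent, uniformly distributed tails. For $\sigma\in\Sigma_J$ and $n\ge J$, modify $\mu_\sigma$ in the blocks $n<j\le\Lambda n$: set the tail equal to $\omega_j$, and set the head to zero if $\omega_j$ is special. Call the result $\mu_{\sigma,n,\omega}$.

\begin{lem}[Random tails]\label{random}
There is a set $\U'\subset\U$ of full measure such that, for $u\in\U'$ and every such $\sigma$, almost surely the images of $\mu\times\mu_{\sigma,n,\omega}$ under $x+uy$ have continuous densities which converge uniformly to $f_{\sigma,u}$ as $n\to\infty$.
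\end{lem}

\begin{proof}
Let $P$ be the set of digit positions beyond $\sigma$ which lie in the head of a block $j$ with $\omega_j$ not special. A tail is special with probability at most $1/5$, so almost surely $P$ has density greater than $2/3$. For every $n$, the digits in $P$ are independent with law $\nu_q$. Hence $|\widehat{\mu_{\sigma,n,\omega}}|\le M^\omega$, where $M^\omega$ is defined like $M_q$ but using only the balanced digits at $q^{m-1}$, $m\in P$.

Almost surely $\int_{-R}^RM^\omega\le C_{\sigma,\omega} R^{1/3+1/20}$. As in \eqref{average}, $M_p(\xi)M^\omega(u\xi)$ is then integrable for almost every $u$. Since $\mu_{\sigma,n,\omega}\to\mu_\sigma$ weakly, Fubini's theorem and dominated convergence finish the proof.
\end{proof}

\subsection{\textit{Proof of Theorem \ref{main}}}

\begin{thm}[Hole building mechanism]\label{mechanism}
Let $u_0\in\U'$, $J\ge0$ and $\eps>0$. There are $J'$ and $u\in\U'$, with $|u-u_0|<\eps$, such that $|\Omega_{J'}(u)|\ge|\Omega_J(u_0)|-\eps$ and $K_1+uK_2$ contains no interval of length $\eps$.
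\end{thm}

\begin{proof}
Let $n$ be large and $J'=\Lambda n$. We now write $\omega$ for a tuple $(\omega_j)_{n<j\le J'}$. Let $\Sigma^\omega$ consist of the strings in $\Sigma_{J'}$ having these tails. For $\sigma\in\Sigma_J$, the measure $\mu_{\sigma,n,\omega}$ is a convex combination of the $\mu_\rho$ with $\rho\in\Sigma^\omega$. So by Lemma \ref{random}, if $n$ is large we can choose finite unions of compact intervals $V_\rho\subset\{f_{\rho,u_0}>0\}$ such that the sets $V^\omega=\bigcup_{\rho\in\Sigma^\omega}V_\rho$ satisfy
\[
\mathbb E\,|V^\omega|\ge|\Omega_J(u_0)|-\eps/2.
\]

Apply Lemma \ref{wiggle} successively for $j=n+1,\dots,J'$, with $\Sigma=\Sigma_{J'}$ and $\theta_j=q^{jk-\ell}$. Each application starts from the previous slope and produces a new slope in $\U'$ and exponents $a_j,b_j$. Write $\Xi_j=p^{a_j}$, and let $u$ be the last slope. By taking the errors small enough at each step, we arrange that $|u-u_0|<\eps$, that the $\Xi_j$ grow as quickly as we wish, and that
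\begin{equation}\label{resonance}
|\Xi_ju-q^{b_j}-\theta_j|<0.01\qquad(n<j\le J').
\end{equation}
Note that if the $j$-th block of $y$ has tail $\omega_j$, then $\theta_jy\in\omega_j+[0,q^{-\ell}]$ modulo $1$.

\emph{The measure persists.} Let $B=[\alpha+q^{-\ell},\alpha+2q^{-\ell})$. The sets
\[
E^\omega=\{t:\Xi_jt\in\omega_j+B \bmod 1\text{ for }n<j\le J'\}
\]
partition $\R$. If $t\in E^\omega$ and $\rho\in\Sigma^\omega$, then $\Xi_jt-\theta_jy\in A$ on $\supp\mu_\rho$ for every $j$. As $f_{\rho,u_0}$ is bounded below on $V_\rho$, part (ii) of Lemma \ref{wiggle} gives $f_{\rho,u}>0$ on $V_\rho\cap E^\omega$, provided the errors are small enough. If the $\Xi_j$ grow quickly enough, then $|V^\omega\cap E^\omega|\ge\mathbb P(\omega)(|V^\omega|-\eps/2)$. Summing over $\omega$ gives the lower bound for $|\Omega_{J'}(u)|$.

\emph{Holes appear.} Let $Y$ be the set of $y\in K_2$ whose heads vanish in all the blocks $n<j\le J'$. It is covered by $Q^nq^{\ell J'}$ intervals of length $Q^{-J'}$. By \eqref{subcrit}, $K_1+uY$ meets only $o(Q^{J'})$ intervals of the grid of mesh $Q^{-J'}$, uniformly for $u\in[1,2]$. So if $n$ is large, any interval $I$ of length $\eps$ contains an interval of length $Q^{-J'}$ which misses $K_1+uY$. If $\Xi_{n+1}\ge2Q^{J'}$ and $\Xi_{j+1}\ge200\,\Xi_j$, the smaller interval contains a point $t$ with $\Xi_jt\in[0.63,0.64]$ modulo $1$ for all $j$.

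Suppose $t=x+uy$ with $x\in K_1$ and $y\in K_2$. Modulo $1$, both $p^{a_j}x$ and $q^{b_j}y$ lie in $[0,1/19]$, since $k\mid b_j$. By \eqref{resonance}, the $j$-th tail of $y$ lies in $[0.51,0.65]$, and so is special. Thus $y\in Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start with any $u_0\in\U'$ and $J=0$. Apply Theorem \ref{mechanism} repeatedly, with errors $\eps_m$ satisfying $\sum\eps_m<|\Omega_0(u_0)|$, to obtain slopes $u_m\to u$. The set $K_1+uK_2$ depends continuously on $u$ in the Hausdorff metric. Hence its measure is upper semicontinuous, and
\[
|K_1+uK_2|\ge|\Omega_0(u_0)|-\sum\eps_m>0.
\]
For the same reason, containing no interval of length $\eps_m$ is an open condition on the slope. If the $\eps_m$ decrease quickly enough, then $u$ satisfies all of these conditions and is as close to $u_0$ as we wish.
\end{proof}

\section{Counting Sparse Approximate Solutions}\label{counting}

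In this section $\de\in(0,1/2]$ is arbitrary, and $p_1=p$, $p_2=q$ are distinct odd primes satisfying \eqref{large}. Put $\lambda_i=\log p_i$ and $\lambda=\max\lambda_i$.

\subsection{\textit{Digits and clouds}}

Each $z\in G=\Z[1/p]\times\Z[1/q]$ has unique finite balanced expansions $z_i=\sum_{a\in\Z}z(i,a)p_i^{-a}$. We call $(i,a)$ a \textbf{site}, and place it at the position $a\lambda_i\in\R$. The \textbf{weight} of $z$ is $w(z)=\sum\sqrt{|z(i,a)|}$; it bounds the number of nonzero digits. Write $|z|=\max|z_i|$ and $\Delta z=z_1-z_2$. The \textbf{start} of $z\neq0$ is $-\log|z|$.

The \textbf{truncation} $z_{\le t}$ keeps the digits at positions $\le t$. With $v_i(t)=p_i^{-\lfloor t/\lambda_i\rfloor}$, its $i$-th coordinate is a multiple of $v_i(t)$ at distance less than $v_i(t)/2$ from $z_i$.

\begin{lem}[Digits]\label{digits}
Let $z,z'\in G$.
\begin{enumerate}[(i)]
\item $w(z\pm z')\le w(z)+w(z')$.
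\item If $z-z'$ has start $s$, then the digits of $z,z'$ differ at a site within $C$ of $s$. Also, their numbers of nonzero digits at positions $\le s$ differ by at most $C$.
\item If $|z-z'|\le2^{-t}$, then the $i$-th coordinate of $z_{\le t}-z'_{\le t}$ is $0$ or $\pm v_i(t)$.
\item At most $C^n2^{\de(w+m)/4}$ elements of weight $\le w$ are supported on a given union of $n$ intervals of total length $m$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose digits $c,c'$ and a carry $\gamma$ produce the digit $d$ and the carry $\gamma'$. It suffices to show $\sqrt{|d|}+|\gamma'|\le\sqrt{|c|}+\sqrt{|c'|}+|\gamma|$. This is clear if $\gamma'=0$. Otherwise at least two of $c,c',\gamma$ are nonzero and $|d|\le|c|+|c'|+|\gamma|-1$, so it follows from concavity.

(ii) Take $i$ with $|z_i-z_i'|=2^{-s}$, and $a$ with $1/2p_i\le p_i^a2^{-s}<1/2$. If the digits at $(i,a+1)$ and $(i,a+2)$ agreed, we would have $\|p_i^a(z_i-z_i')\|<p_i^{-2}$, which is false.

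Next, $z(i,a)=0$ exactly when $\|p_i^{a-1}z_i\|<1/2p_i$. Consider sites at positions $\le s-3\lambda$. If exactly one of $z(i,a),z'(i,a)$ vanishes, then $p_i^{a-1}z_i$ and $p_i^{a-1}z_i'$ are within $p_i^{a-1}2^{-s}$ of $\pm1/2p_i$ modulo $1$. Multiplying by positive powers of $p_i$ moves this point to $1/2$, so both elements have nonzero digits at all later sites $(i,a')$ in this range. Thus there is at most one such site for each $i$.

Part (iii) holds because $2^{-t}\le v_i(t)$, and (iv) follows from \eqref{large}.
\end{proof}

\begin{defn}[Clouds]
Let $t_0\le t_1<t_2$. A finite set $X\subset G$ is a \textbf{cloud} of type $(t_0,t_1,t_2)$ if each difference $z$ of distinct elements has its start in $[t_0,t_1]$ and satisfies $|\Delta z|\le2^{-t_2}$. Its \textbf{aspect} is $(t_2-t_0)/(t_2-t_1)$, and its \textbf{weight} is the largest weight of an element. We write $S(X)$ for the set of $t\in\Z$ such that some difference has its start in $[t,t+1]$.
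\end{defn}

\begin{thm}[Clouds are small]\label{count}
A cloud of aspect $\le\rho$ and weight $\le w$ has at most $C_\rho2^{2\de w}$ elements.
\end{thm}

Any finite set of pairs $(n,n)$ is a cloud of aspect $\le2$, so this implies Theorem \ref{sparse}.

We will use the following covering bound. For $J=[t,t']$, let $2^{h(J)}$ be the largest size of a subset of $X$ whose differences all start in $J$. Then $h(J)\le C(1+|J|)$. By taking a maximal separated subset, any subset of $X$ of diameter $\le2^{-t}$ splits into at most $2^{3h(J)}$ sets of diameter $<2^{-t'}$. So, for any family of intervals covering all the starts,
\begin{equation}\label{chain}
\log\#X\le3\sum_Jh(J).\qquad\text{In particular,}\quad\log\#X\le C\,\#S(X).
\end{equation}

\subsection{\textit{Clouds with a common support}}

We use Baker's theorem \cite{Ba} in the following form. Let $h\ge1$, let $r>0$ be a rational of height at most $2^h$, and let $a,b$ be integers with $|a|,|b|\le B$. If $p^aq^br\ne1$, then
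\begin{equation}\label{baker}
|p^aq^br-1|\ge2^{-Ch\log(2+B/h)}.
\end{equation}
(Take the free parameter in \cite{Ba} to be $\min(1/4,h/B)$.)

Say that $t\in\Z$ is \textbf{$m$-resonant} for a nonzero pair $N\in\R^2$ if
\[
|N_1v_1(t)-N_2v_2(t)|\le2^{-m}\max_i|N_iv_i(t)|.
\]

\begin{lem}[Resonances are rare]\label{rare}
For $m\ge1$, the $m$-resonant integers for a given $N$ have upper Banach density at most $C2^{-m}$. At most $C$ of them lie in any interval of length $2^{m/C}$.
\end{lem}

\begin{proof}
Write $v_i(t)=p_i^{-a_i}$. The condition confines $a_1\lambda_1-a_2\lambda_2$ to an interval of length $C2^{-m}$, and each $a_1$ arises from at most $C$ values of $t$. The first claim follows from unique ergodicity of the rotation by $\lambda_1/\lambda_2$. The second follows from \eqref{baker} with $r=1$.
\end{proof}

A cloud $X$ is \textbf{$m_0$-tame} if, for all $t\in S(X)$ and all integers $m\ge m_0$, each element has weight at most $m$ on $(t,t+m]$.

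\begin{prop}[Common support]\label{rank}
Let $X$ be an $m_0$-tame cloud of type $(t_0,t_1,t_2)$ and aspect $\le\rho$. Suppose its elements have the same digits at all sites of position $\le t_2$ outside a finite set $T$. Then, for every $\eta>0$,
\[
\log\#X\le\eta\,\#T+C(\eta,m_0,\rho).
\]
\end{prop}

\begin{proof}
We choose $D$ large, then $\eps$ small, then $m$ large. We may assume $t_2-t_1\ge m$, as otherwise $\#X$ is bounded. Put $S=S(X)$, so that $\#S\le C\#T$ by Lemma \ref{digits}(ii). We discard parts of $S$ in turn, accounting for them by \eqref{chain}.

\emph{Step 1: $S$ is thin.} Let $t\in S$ and $m_0\le m'\le m$. By Lemma \ref{digits}(iii), a difference starting in $[t,t+1]$ has coordinates $N_iv_i(t)+O(2^{-t-m'})$. Here $N$ is determined by two elements of $\{0,\pm1\}$ and by the digit differences on $(t,t+m']$, indexed relative to $t$. So $t$ is $(m'-C)$-resonant for $N$. By tameness and Lemma \ref{digits}(iv), $N$ belongs to a fixed list of $C2^{\de m'}$ pairs. Taking $m'$ large and then $m$ large, Lemma \ref{rare} shows that $S$ has at most $\eps^2m$ points in each interval of length $m$.

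Discard the $t\in S$ for which $(t,t+m]$ contains more than $\eps m$ sites of $T$. They lie in at most $2\#T/\eps m$ intervals of length $m$, so there are at most $2\eps\#T$ of them. For the other $t$, take $m'=m$ above. Now $N$ belongs to a list of $2^{\eps'm}$ pairs, where $\eps'\to0$ as $\eps\to0$. Put $H=2^{m/C}$. By Lemma \ref{rare}, what remains of $S$ has at most $H^\gamma$ points in each interval of length $2H$, where $\gamma\to0$ as $\eps\to0$.

\emph{Step 2: $S$ splits into separated pieces.} Let $n(t,g)$ count the remaining points within $g$ of $t$. Consider the radii $g=(D+1)^j\sqrt H\le H/(D+1)$, $j\ge0$. For each $t$, at most $\gamma\log H$ of them satisfy $n(t,(D+1)g)\ge2n(t,g)$. So for some such $g$, this inequality holds for at most $C\gamma\log D\cdot\#T$ points $t$. Discard these.

No two of the points left are at a distance in $(2g,Dg]$, since the one with the smaller $n(t,g)$ would have been discarded. So the remaining starts are covered by intervals $J=[t_J,t_J+3g]$, with the $t_J\in S$ at least $Dg$ apart. Call these intervals pieces.

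\emph{Step 3: the separation improves.} Suppose $Dg\le t_2-t_1$. Let $R=(\log D)^2$ and $K(D)=\lfloor\log D/(2\log R)\rfloor$. The intervals $(t_J+y,t_J+Ry]$, for $y=R^jg$ and $1\le j\le K(D)$, are pairwise disjoint. Choose $y$ so that they contain at most $\#T/K(D)$ sites of $T$ in total. Let $T_J$ be the set of those sites in the interval belonging to $J$. Discard the pieces with $h(J)\le\lambda\#T_J$.

For any other piece, the pigeonhole principle gives two elements of $X$ which agree on $(t_J+y,t_J+Ry]$ and whose difference starts in $J$. Subtracting their truncations at $t_J+y$, we obtain
\[
r_J\,v_1(t_J)/v_2(t_J)=1+O(2^{-Ry/2}),
\]
with $r_J$ a rational of height at most $2^{3y}$. Divide these relations for two pieces at distance $d\ge Dg$. This gives $p^aq^br=1+O(2^{-Ry/2})$, where $r$ has height at most $2^{6y}$ and $|a|,|b|$ are comparable to $d$. As $y\le\sqrt Dg$, the $p$-adic valuation shows that $p^aq^br\ne1$. So \eqref{baker} gives $d\ge y2^{R/C}\ge D^2g$, if $D$ is large.

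Repeat Step 3 with $D^2,D^4,\dots$ until the separation exceeds $t_2-t_1$. At most $\rho+1$ pieces are then left, each with $h(J)\le Cg$. By \eqref{chain},
\[
\log\#X\le C\Big(\eps+\gamma\log D+\sum_{j\ge0}\frac1{K(D^{2^j})}\Big)\#T+C\rho H.
\]
The series tends to $0$ as $D\to\infty$, and the proposition follows.
\end{proof}

\subsection{\textit{Locating the starts}}

The elements of a general cloud have no common support. We will show that, at a small cost, the starts can nevertheless be confined to a set of size $O(w)$. The tool is the interval result of Evertse and Ferretti \cite[Theorem 1.2]{EF}, together with the description of the exceptional subspace given just after it.

\begin{thm}[Evertse--Ferretti]\label{EF}
Let $n\ge2$, $0<\kappa\le1$, and let $\mathcal S$ be a finite set of places of $\Q$. For $v\in\mathcal S$, let $L_{1v},\dots,L_{nv}$ be distinct forms among $X_1,\dots,X_n,X_1+\dots+X_n$. Let $c_{iv}$ be reals with $\sum_ic_{iv}=0$ and $\sum_v\max_ic_{iv}\le1$. Put $\varpi=\kappa^{-1}\ln6n$. There are at most $10^52^{2n}n^{10}\kappa^{-2}\ln(6n/\kappa)$ numbers $P_j$ with the following property. If $P\ge n^{1/\kappa}$, and some $x\in\Q^n$ with no vanishing non-empty subsum of coordinates satisfies
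\[
\prod_{v\in\mathcal S}\max_i|L_{iv}(x)|_vP^{-c_{iv}}\prod_{v\notin\mathcal S}\max_i|x_i|_v\le P^{-\kappa},
\]
then $P\in[P_j,P_j^\varpi)$ for some $j$.
\end{thm}

Let $F$ be a large integer and $L=F^3$.

\begin{lem}[Sparse determinants]\label{det}
For each integer $x\ge0$, all but $C_FL^{4x}$ integers $l\ge1$ have the following property, where $g=L^{l-x}$ and $h=g/L$. Let $L^{l+1}\le|s-s'|<L^{l+2}$. Suppose each coordinate $z_i$ of $z\in G$ is a sum of at most $5F$ terms $cp_i^{-a}$, with $c\in\Z$, $|c|\le2^{2h}$ and $|a\lambda_i-s|\le g$. Suppose the same holds for $z'$ and $s'$. Then
\[
|z_1z_2'-z_2z_1'|\ge2^{-g/4}|z_1z_2'|.
\]
\end{lem}

\begin{proof}
We may assume $g$ is large, since this excludes only $x+C_F$ values of $l$. Expand the determinant into at most $50F^2$ nonzero terms $y_j=c_jp^{-a_j}q^{-b_j}$, with $|c_j|\le2^{4h}$. We claim that, outside the exceptional values of $l$:
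\begin{enumerate}[(I)]
\item a subsum which has no vanishing subsum is at least $2^{-g/8}$ times its largest term, in modulus;
\item no minimal vanishing subsum contains terms from both products.
\end{enumerate}
Granting this, delete minimal vanishing subsums until none is left. By (II), neither product changes. A remaining term has modulus at least $|z_1z_2'|/25F^2$, so (I) proves the lemma.

Choose $A_j,B_j\in h\Z$ within $h$ of $a_j\lambda_1-s$ and $b_j\lambda_2-s$. Put
\[
e_{jp}=A_j+h,\qquad e_{jq}=B_j+h,\qquad e_{j\infty}=6h-A_j-B_j.
\]
Then $\log|y_j|_v\le e_{jv}+s_v$ for $v\in\mathcal S=\{p,q,\infty\}$, where $(s_p,s_q,s_\infty)=(s,s,-2s)$. At all other places $|y_j|_v\le1$. The shifts $s_v$ cancel in products over $v$, so we refer to the $e_{jv}$ as the bounds. Note that $\sum_ve_{jv}=8h$.

If (I) fails, use the terms of the subsum as coordinates. Take the coordinate forms at each place, except that at $\infty$ the largest coordinate is replaced by the sum, whose bound is smaller by $g/8$.

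If (II) fails, two terms of the subsum have $|A_j-A_{j'}|\ge Lg/2$. Their $p$-adic valuations differ, so the subsum has at least three terms. Also $\sum_v\max_je_{jv}\ge Lg/2$. Use all but one of the terms as coordinates, so that the last term is minus their sum. At each place, take as forms all the terms, up to sign, except one with the largest bound.

In either case we have a point of $\Q^n$ with no vanishing subsum, where $2\le n\le50F^2$. The bounds $e'_{iv}$ for its forms add up to at most $400F^2h-g/8\le-g/10$. Put
\[
\log P=100L^{l+2},\qquad c_{iv}=\Big(e'_{iv}-\frac1n\sum_je'_{jv}\Big)\Big/\log P.
\]
The product in Theorem \ref{EF} is at most $2^{-g/10n}\le P^{-\kappa}$, with $\kappa=L^{-x}/C_F$.

For fixed $x$, the forms and the $c_{iv}$ come from a list of $C_FL^x$ systems which does not depend on $l$. Indeed, each of the integers $A_j/h$, $B_j/h$ is within $L+1$ of either $0$ or $(s'-s)/h$, and $|s'-s|/h<L^{x+3}$. For each system, Theorem \ref{EF} leaves at most $C_FL^{3x}$ values of $l$.
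\end{proof}

\begin{prop}[Localization]\label{local}
For each $\eta>0$ there is $C_1(\eta)$ with the following property. If $w$ is large in terms of $\eta$ and $\rho$, then every cloud of aspect $\le\rho$ and weight $\le w$ is a union of at most $2^{\eta w}$ clouds $X'$ with $\#S(X')\le C_1(\eta)w$.
\end{prop}

\begin{proof}
We may assume $t_2-t_1$ is large, since otherwise $\#S(X)\le C\rho$. Let $x(l)$ be the largest $x\le l/2$ such that $l$ is not exceptional in Lemma \ref{det} for any of $0,\dots,x$. This is defined for large $l$, and $\#\{l:x(l)\le x\}\le C_FL^{4x}$. So we can fix a large $l_0$ with
\begin{equation}\label{kraft}
\sum_{l\ge l_0}L^{-5x(l)}\le1.
\end{equation}

\emph{Flagged nodes.} A node of level $l\ge1$ and index $j$ is an interval $[jL^l,(j+1)L^l)$. Fix $z\in X$. A node is \emph{crowded} if more than $F$ of its $L$ children contain nonzero digits of $z$. It is \emph{marked} if it or an adjacent node of the same level is crowded. There are at most $w/F$ crowded nodes, and so at most $3w/F$ marked nodes.

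A node of level $l\ge l_0$ is \emph{bad} if it is the top of a chain of nested nodes, of levels $l,l-1,\dots,l-x(l)$, at least a quarter of which are marked. Go through the bad nodes in decreasing order of level. Whenever one is not yet flagged, \emph{flag} all the nodes of such a chain. The chosen chains are disjoint. So every bad node is flagged, and at most $U=12w/F$ nodes are flagged.

\emph{Classes.} Cover $[t_0,t_1]$ by at most $\rho$ consecutive half-open intervals of length $t_2-t_1$, which we call sections. Reading from left to right, write a symbol for each nonzero digit of $z$ (not recording its value), for each endpoint of a section, and for each endpoint of a flagged node, the last as properly nested brackets. Record which consecutive endpoints coincide. For each flagged node, record its index modulo $L^3$ and whether it is the top of a chain; if it is, record its level too. These data determine the levels of all the flagged nodes.

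There are at most $w$ digit symbols and $2U+\rho+1$ other symbols. The top levels satisfy $\sum(x(l)+1)\le U$, so by \eqref{kraft} there are at most $(U+1)L^{5U}$ possible lists of them. Hence, for large $w$, there are at most $2^{Cw(\log F)/F}$ possible records. Choose $F$ so that this is at most $2^{\eta w}$. Let $X'$ consist of the elements with a given record.

\emph{The starts within a class.} For $z\in X'$, the recorded endpoints cut $\R$ into half-open cells, which we number from left to right. For each cell, the record determines the section containing it, the levels and residues of the flagged nodes containing it, and the numbers of nonzero digits before it and in it.

Let $s$ be the start of $z-\tilde z$, with $z,\tilde z\in X'$. By Lemma \ref{digits}(ii), we may suppose that $s$ is within $C$ of the $n$-th nonzero digit of $z$, and then $\tilde z$ has $n+O(1)$ nonzero digits up to $s$. Assign to $s$ the pair of numbers of the cells of $z$ and of $\tilde z$ which contain it. Endpoints of flagged nodes lie on a grid of mesh at least $L^{l_0/2}$, so $n$ determines the first cell up to $O(1)$ choices. A second cell containing $j$ digits is compatible with only $j+O(1)$ values of $n$. Thus at most $Cw$ pairs occur.

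It remains to show that two starts $s,s'$ with the same pair satisfy $|s-s'|<L^{l_0+1}$. Otherwise $L^{l+1}\le|s-s'|<L^{l+2}$ for some $l\ge l_0$. The nodes of level $l$ containing $s$ and $s'$ have different indices modulo $L^3$. So neither of the two cells is recorded as lying in a flagged node of level $l$. Hence the node containing $s$ is not bad for the two elements which produce $s$, and likewise for $s'$. There is therefore an $x\in[0,x(l)]$ for which the nodes of level $l-x$ containing $s$ and $s'$ are unmarked for the corresponding elements.

Let $g=L^{l-x}$ and $y=z_{\le s+g}-\tilde z_{\le s+g}$, and define $y'$ from $s'$ in the same way. Use Lemma \ref{digits}(iii) at $s$, and combine the digits in each child node into one term. This shows that $y,y'$ satisfy the hypotheses of Lemma \ref{det}. On the other hand, $s$ and $s'$ lie in one section, so $g\le t_2-t_1$. Thus $y_1/y_2$ and $y_1'/y_2'$ are $1+O(2^{-g})$, and $|y_1y_2'-y_2y_1'|\le C2^{-g}|y_1y_2'|$. This contradicts Lemma \ref{det}.
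\end{proof}

\subsection{\textit{Proof of Theorem \ref{count}}}

We add together independent samples from a nearly extremal cloud. Proposition \ref{rank} shows that the sum nearly determines the summands. Proposition \ref{local} shows that a fixed part of its weight falls on a small set of sites and is wasted. These two facts contradict extremality.

\begin{proof}
Let $\phi_\rho(w)$ be the supremum of $\log\#X$ over clouds of aspect $\le\rho$ and weight $\le w$, and let
\[
\de^*=\sup_\rho\,\limsup_{w\to\infty}\phi_\rho(w)/w.
\]
This is finite, by Proposition \ref{local} and \eqref{chain}. It suffices to show $\de^*\le\de$, so suppose $\de^*>\de$.

Let $\mathcal N(X)$ be the set of sites within $C$ of $S(X)$, where $C$ is such that distinct elements of $X$ differ on $\mathcal N(X)$ (Lemma \ref{digits}(ii)). Apply Proposition \ref{local} with $\eta=\de/4$, and count digit strings on each of the sets $\mathcal N(X')\subset\mathcal N(X)$. This gives a constant $c_0\in(0,1)$, independent of $\rho$, with the following property for large $w$:
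\begin{itemize}
\item[$(*)$] In a cloud $X$ of aspect $\le\rho$ and weight $\le w$, at most $2^{\de w/2}$ elements have fewer than $c_0w$ nonzero digits in $\mathcal N(X)$.
\end{itemize}

Now let $\eta$ be small. Below, the constants in $O(\eta)$ do not depend on $\eta$.

\emph{Step 1: preparing the cloud.} For some $\rho$ and arbitrarily large $w$, Proposition \ref{local} provides a cloud $X$ of aspect $\le\rho$ and weight $\le w$ with
\begin{equation}\label{extremal}
\log\#X\ge(\de^*-O(\eta))w,\qquad\#S(X)\le C_1(\eta)w.
\end{equation}
For $z\in X$, let $\mathcal D(z)$ be the union of the intervals $(t,t+m]$, with $t\in S(X)$ and $m\ge m_0$ an integer, on which $z$ has weight greater than $m$. Let $w_1$ be the weight of $z$ on $\mathcal D(z)$, rounded up. Then $\mathcal D(z)$ has length at most $2w_1$. It has at most $2w/m_0$ components, and their left endpoints lie in $S(X)$.

If $m_0$ is large in terms of $\eta$, it follows from Lemma \ref{digits}(iv) that, for each $w_1$, there are at most $2^{\eta w+3\de w_1/4}$ possibilities for $\mathcal D(z)$ and the digits on it. Pass to the most common $w_1$ and then to the most common possibility, and subtract the shared digits. The result is an $m_0$-tame cloud of weight $\le w-w_1+1$, whose size has logarithm at least $(\de^*-O(\eta))w-3\de w_1/4$. By the definition of $\de^*$, this forces $w_1=O(\eta)w$.

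So we may assume that $X$ is tame and satisfies \eqref{extremal}. Put $\mathcal N=\mathcal N(X)$. By $(*)$, after removing at most half of $X$, each element has at least $c_0w$ nonzero digits in $\mathcal N$. Since $\#X\to\infty$, we also have $t_2-t_1\to\infty$.

Choose $M=M(\eta)$ with $\#\mathcal N\log(2^\lambda M)\le\eta Mw$. Let $z^1,\dots,z^M$ be independent and uniform on $X$. Put $t'=(t_1+t_2)/2$, and let $Z$ be the truncation of $\sum z^j$ at $t'+\lambda$. Write $\mathbb H$ for Shannon entropy.

\emph{Step 2: a lower bound for $\mathbb H(Z)$.} Fix $n$ with $3^n\ge2M$. For a site $\iota$, let $\pi_\iota$ be the probability that $z^1$ has a nonzero digit within $n\lambda$ of $\iota$. Then $\sum\pi_\iota\le C_Mw$. For a small $\pi>0$, let $T$ consist of the sites with $\pi_\iota\ge\pi$ and the sites within $\lambda$ of a nonzero digit of $Z$. This set is determined by $Z$, and $\#T\le C_Mw/\pi$.

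Suppose that $z^1(i,a)\ne0$, with $a\lambda_i\le t'$, and that the other $z^j$ have zero digits at $(i,a),\dots,(i,a+n)$. Then $\|p_i^{a-1}\sum_jz_i^j\|\ge1/4p_i$. So $Z$ has a nonzero digit at $(i,a)$ or $(i,a+1)$, and $(i,a)\in T$.

For sites $\iota$ at positions $\le t'$, put $Y_\iota=z^1(\iota)$ if $\iota\notin T$, and $Y_\iota=0$ otherwise. We have just shown that $\mathbb P(Y_\iota\ne0)\le M\pi_\iota^2$. Also $Y_\iota=0$ if $\pi_\iota\ge\pi$. Hence
\[
\mathbb H(Y)\le C_M\sum_{\pi_\iota<\pi}\pi_\iota^{3/2}\le C_M\sqrt\pi\,w\le\eta w
\]
for small $\pi$. Given $(Z,Y)$, the possible values of $z^1$ form a tame cloud of type $(t_0,t_1,t')$ and aspect $\le2\rho$, and they agree outside $T$ up to position $t'$. By Proposition \ref{rank}, $\mathbb H(z^1\mid Z,Y)\le\eta w$ for large $w$. Therefore
\begin{equation}\label{lower}
\mathbb H(Z)\ge M\big(\log\#X-\mathbb H(z^1\mid Z)\big)\ge(\de^*-O(\eta))Mw.
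\end{equation}

\emph{Step 3: an upper bound for $\mathbb H(Z)$.} For each value of $Z$, choose one tuple producing it. Write $\sum z^j=\zeta'+\zeta''$, where $\zeta'$ is the sum of the parts of the $z^j$ supported on $\mathcal N$. There are at most $(2^\lambda M)^{\#\mathcal N}\le2^{\eta Mw}$ values of $\zeta'$. By Lemma \ref{digits}(i), $w(\zeta'')\le(1-c_0)Mw$.

Fix $\zeta'$. Each corresponding $\zeta''$ is within $2^{-t'}$ of at most $C$ others. So a fixed proportion of them form a cloud of type $(t_0-\log M,\,t',\,t_2-\log M)$, which has aspect $\le3\rho$ for large $w$. Thus
\[
\mathbb H(Z)\le\big((1-c_0)\de^*+O(\eta)\big)Mw.
\]
For small $\eta$, this contradicts \eqref{lower}.
\end{proof}

\section{Proof of the Slope Wiggling Lemma}\label{wiggleproof}

We return to the parameters of Section \ref{mech}, so that $\de=\beta/100$. Constants may now also depend on $\theta$ and $u_0$.

\subsection{\textit{Choosing the exponents}}

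\begin{lem}[Very sparse solutions]\label{stewart}
Suppose $z\in G$ has at most $\omega$ nonzero digits and start $s$, where $|s|\le T$ and $T\ge4$. If $|\Delta z|\le2^{-d}|z|$ with $d\ge(C\log T)^{\omega+2}$, then some truncation of $z$ equals $(n,n)$ for an integer $n\ne0$. In particular, $s<2$.
\end{lem}

\begin{proof}
Let $R=C\log T$. For some $h=R^j$ with $1\le j\le\omega+1$, there is no nonzero digit in $(s+h,s+Rh]$. Then $z'=z_{\le s+h}$ satisfies $z_1'/z_2'=1+O(2^{-Rh})$. This ratio is $v_1(s)/v_2(s)$ times a rational of height at most $2^{3h}$. If $C$ is large, \eqref{baker} forces $z_1'=z_2'$. This number lies in $\Z[1/p]\cap\Z[1/q]=\Z$.
\end{proof}

For $R\ge0$, let $\Psi_R(u)$ be the sum of $2^{-\de w(N)}$ over all $N\in\Z^2$ with $|N_1|\ge R$ and $|uN_1-N_2|\le9$. A given $N$ with $N_1\ne0$ is counted for a set of $u$ of measure at most $18/|N_1|$. So \eqref{large} gives $\int_1^2\Psi_0<\infty$.

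Let $\U$ be the set of $u_0\in(1,2)$ for which there is a measurable set $\K\ni u_0$ such that $\Psi_0$ is bounded on $\K$, $\Psi_R\to0$ uniformly on $\K$, and $\K$ meets each neighborhood of $u_0$ in positive measure. By Egorov's theorem, $\U$ has full measure. Fix $u_0\in\U$, such a set $\K$, and the integers $k,\theta$.

Given exponents $a,b$, we write $\tau=b\log q$ and $\theta'=p^au-q^b$. To $N\in\Z^2$ we associate $\zeta=(N_1/p^a,N_2/q^b)\in G$. Then $w(\zeta)=w(N)$, and
\begin{equation}\label{translate}
2^\tau\Delta\zeta=uN_1-N_2-\theta'\zeta_1.
\end{equation}

\begin{lem}[Good exponents]\label{good}
For each $\eps'>0$, there are arbitrarily large $a,b$ with $k\mid b$ such that the following holds. If $|\theta'-\theta|\le1$, then $|u-u_0|<\eps'$, and for all $R\ge0$,
\begin{equation}\label{homog}
\sum_{\substack{R\le|N_1|\le2^{\tau/2+2}\\|uN_1-N_2|\le4}}2^{-\beta w(N)/4}\le\sup_\K\Psi_R+\eps'.
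\end{equation}
\end{lem}

\begin{proof}
Consider the multiples $b$ of $k$ in $[T,2T]$, and put $a=\lfloor b\lambda_2/\lambda_1\rfloor$. Let $V$ be an open neighborhood of $\K\cap(u_0-\eps'/2,u_0+\eps'/2)$. By equidistribution, for large $T$ at least $cT$ of these $b$ satisfy $q^b/p^a\in V$. Here $c>0$ does not depend on $V$. We will choose an integer $l_1$ large, then $V$ small, then $T$ large.

For $l\ge l_1$, write $d=2^l$. Call $b$ \emph{$l$-bad} if $d\le\tau$ and there is $z\in G$ with the following properties: it has at most $3\sqrt l$ nonzero digits, all at positions $\le\tau$; its start $s\ge2$ lies in $[\tau-3d,\tau]$; and $|\Delta z|\le2^{-d/3}|z|$.

By Lemma \ref{stewart}, no $b$ is $l$-bad when $l\ge(\log\log T)^3$. For smaller $l$, the integer $\lfloor s\rfloor$ is $(d/3)$-resonant for one of at most $(Cd)^{3\sqrt l}\le2^{l^2}$ fixed pairs. By Lemma \ref{rare}, the number of $l$-bad $b$ is at most $Cd\,2^{l^2}(1+T2^{-d/C})$. The sum of these bounds is less than $cT$ when $l_1$ and $T$ are large. So we may fix $b$, with $q^b/p^a\in V$, which is not $l$-bad for any $l\ge l_1$.

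If $V$ is small and $T$ is large, then $|u-u_0|<\eps'$. Moreover, there is $u'\in\K$ so close to $u$ that
\begin{equation}\label{close}
|uN_1-N_2|\le8\ \text{ and }\ \log|N_1|\le2^{l_1}\quad\Longrightarrow\quad|u'N_1-N_2|\le9.
\end{equation}

Let $X$ be the set of $\zeta$ occurring in \eqref{homog} when $R=0$. By \eqref{translate}, $|\Delta\zeta|\le C2^{-\tau}$ on $X$. For $2^{l_1}\le d\le\tau$, let $w_l(\zeta)$ be the weight of $\zeta$ on $(\tau-2d,\tau-d/2]$. Then $\sum_lw_l\le2w$. The \emph{signature} of $\zeta$ is the sequence $(n_l)$, where $n_l=0$ if $w_l\le\sqrt l$, and $n_l=\lceil w_l\rceil$ otherwise.

Let $Y\subset X$ have constant signature and diameter at most $2^{2d-\tau}$. We claim that $Y$ splits into at most $2^{3\de n_l}$ sets of diameter at most $2^{d-\tau}$.

If $n_l=0$, suppose that two elements of $Y$ are more than $2^{d-\tau}$ apart. By Lemma \ref{digits}(i) and (iii), the difference of their truncations at $\tau-d/2$ has weight at most $2\sqrt l+2$. This difference makes $b$ $l$-bad, a contradiction.

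If $n_l>0$, take a maximal $2^{d-\tau-1}$-separated subset of $Y$. Its elements have at most $9$ different truncations at $\tau-2d$. For each such truncation, their parts on $(\tau-2d,\tau-d/2]$ form a cloud of aspect $\le4$ and weight $\le n_l$. Since $n_l\ge\sqrt{l_1}$ is large, Theorem \ref{count} proves the claim.

So the elements with a given signature lie in at most $\prod2^{3\de n_l}$ sets of diameter at most $2^{2^{l_1}-\tau}$. In each of these sets, subtract an element of least weight. This at most doubles the weights. By \eqref{close}, the sum of $2^{-\beta w/8}$ over the set is therefore at most $\Psi_0(u')\le C$. The remaining factor $2^{-\beta w/8}$ is at most $\prod2^{-4\de n_l}$. Thus the nonzero signatures contribute at most
\[
C\Big(\prod_{l\ge l_1}\Big(1+\sum_{n\ge\sqrt l}2^{-\de n}\Big)-1\Big)\le\eps'
\]
if $l_1$ is large. The elements with zero signature are within $2^{2^{l_1}-\tau}$ of $0$. By \eqref{close}, they contribute at most $\Psi_R(u')$.
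\end{proof}

\subsection{\textit{Minor arcs}}

The next lemma says that, for our slopes, only frequencies near small multiples of $p^a$ matter. Let
\[
\mathfrak M_R=\bigcup_{|n|\le R}[np^a-R,\,np^a+R].
\]

\begin{lem}[Minor arcs]\label{minor}
For each $\eps>0$, there is $R$ with the following property. For all small $\eps'>0$, there are $a,b>1/\eps'$ with $k\mid b$, and a set of $u$ of positive measure, such that $|u-u_0|<\eps'$, $|\theta'-\theta|<\eps'$, and
\[
\int_{\R\setminus\mathfrak M_R}M_p(\xi)M_q(u\xi)\,d\xi\le\eps.
\]
\end{lem}

\begin{proof}
Take large $a,b$ from Lemma \ref{good}. The condition $|\theta'-\theta|<\eps'$ defines an interval of $u$ of length $2\eps'p^{-a}$. By \eqref{average}, the contribution of $|\xi|\ge p^a2^{\tau/3}$ has mean at most $C2^{-\tau/5}/\eps'$ over this interval. So, for large $\tau$, it is at most $\eps/3$ for at least half of these $u$.

To each other $\xi$, associate the pair $N$ of integers nearest to $\xi$ and $u\xi$. Then $|uN_1-N_2|\le2$, and each $N$ contributes at most $2^{-\beta w(N)}$ to the integral. Let $\zeta^0$ be the truncation of $\zeta$ at $3\tau/5$. We have $|\zeta^0|\le C2^{\tau/3}$, and \eqref{translate} gives $|\Delta\zeta^0|\le C2^{-3\tau/5}$.

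Apply Theorem \ref{count} to a maximal $2^{-\tau/2-2}$-separated set of the $\zeta^0$ with $j-1<w(\zeta^0)\le j$. It shows that the corresponding $\zeta$ lie in $C2^{2\de j}$ sets of diameter at most $2^{-\tau/2}$. In each set, subtract an element of least weight and use \eqref{homog} with $R=0$. This bounds the sum of $2^{-\beta w/2}$ over the set by $C$. So the terms with $w(\zeta^0)>W$ contribute at most
\[
C\sum_{j>W}2^{(2\de-\beta/2)j}\le\eps/3,
\]
for an integer $W$ which does not depend on $\eps'$.

Now suppose $w(\zeta^0)\le W$. If $\tau$ is large and $\zeta^0$ starts before $\tau/2$, then Lemma \ref{stewart} shows that a truncation of $\zeta^0$ is a pair of equal nonzero integers. Remove it and repeat. We find that
\[
|\zeta-(n,n)|\le2^{1-\tau/2}
\]
for an integer $n$ with $w(n,n)\le W$. By Theorem \ref{count}, $|n|\le R_0$ for some $R_0=R_0(W)$.

Put $N'=N-(np^a,\,nq^b+n\theta)$. Then $w(N')\le w(N)+C_W$ and $|uN_1'-N_2'|\le2+R_0\eps'\le4$. If $R\ge R_0$ and $\xi\notin\mathfrak M_R$, then $|N_1'|\ge R-1$. By \eqref{homog}, these terms contribute at most $C_W(\sup_\K\Psi_{R-1}+\eps')$. This is at most $\eps/3$ for $R$ large and $\eps'$ small.
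\end{proof}

\subsection{\textit{Proof of Lemma \ref{wiggle}}}

\begin{proof}
By Theorem \ref{count}, $\sum_nM_p(n)M_q(n)<\infty$. So the law of $x+y$ modulo $1$ under $\mu\times\mu_\varnothing$ has a continuous density $g$, whose Fourier series converges absolutely. Choose an arc $A$ on which $g\ge g_0>0$. For $u\in\U$ we have $\Psi_0(u)<\infty$, so all the densities $f_{\sigma,u}$ are defined.

Let $\eps_1>0$. Apply Lemma \ref{minor} with $\eps_1$ in place of $\eps$, and let $\eps'\to0$. For $\sigma\in\Sigma$,
\[
\widehat{f_{\sigma,u}}(np^a+\eta)=\int e\big(-n(p^ax+q^by)\big)\,e\big(-n\theta'y-\eta(x+uy)\big)\,d\mu(x)\,d\mu_\sigma(y).
\]
The first factor depends only on the digits of $x$ after the $a$-th and the digits of $y$ after the $b$-th. Its mean is $\widehat g(n)$. Up to $o(1)$, the second factor depends only on the earlier digits. So, uniformly for bounded $n$ and $\eta$, the integral converges to $\widehat g(n)\Phi(n,\eta)$, where
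\[
\Phi(n,\eta)=\int e\big(-n\theta y-\eta(x+u_0y)\big)\,d\mu(x)\,d\mu_\sigma(y).
\]
By Fatou's lemma and Lemma \ref{minor}, the total mass of $|\widehat g\,\Phi|$ outside the region $|n|,|\eta|\le R$ is at most $C_\sigma\eps_1$. Hence
\[
F_\sigma(t,\varphi)=\sum_n\widehat g(n)e(n\varphi)\int\Phi(n,\eta)e(\eta t)\,d\eta
\]
converges absolutely. By Fourier inversion, for small $\eps'$ we have
\[
|f_{\sigma,u}(t)-F_\sigma(t,p^at)|\le3C_\sigma\eps_1\qquad\text{for all }t.
\]

For fixed $\varphi$, the function $F_\sigma(\cdot,\varphi)$ is the continuous density of the image of the measure $g(\varphi-\theta y)\,d\mu(x)\,d\mu_\sigma(y)$ under $x+u_0y$. If $\varphi-\theta y\in A$ on $\supp\mu_\sigma$, it follows that $F_\sigma(\cdot,\varphi)\ge g_0f_{\sigma,u_0}$ everywhere. Take $\varphi=p^at$, and choose $\eps_1$ with $3C_\sigma\eps_1\le\eps$ for all $\sigma\in\Sigma$. This gives (ii), and (i) holds once $\eps'<\eps$.
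\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} A. Baker, A sharpening of the bounds for linear forms in logarithms II, \emph{Acta Arith.} 24 (1973), 33--36.

\bibitem{BC} T. F. Bloom and E. Croot, Integers with small digits in multiple bases, arXiv:2509.02835.

\bibitem{BE} Y. Bugeaud and J.-H. Evertse, On two notions of complexity of algebraic numbers, \emph{Acta Arith.} 133 (2008), 221--250.

\bibitem{CJPPS} M. Cs\"ornyei, T. Jordan, M. Pollicott, D. Preiss and B. Solomyak, Positive-measure self-similar sets without interior, \emph{Ergodic Theory Dynam. Systems} 26 (2006), 755--758.

\bibitem{EF} J.-H. Evertse and R. G. Ferretti, A further improvement of the Quantitative Subspace Theorem, \emph{Ann. of Math.} 177 (2013), 513--590; arXiv:1008.2340.

\bibitem{JS} X. Jin and T. Sahlsten, Diophantine conditions for absolute continuity of projections for self-similar measures, arXiv:2611.12607.

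\bibitem{LY} J. Li and S. Yang, Arithmetic sums and products of infinite multiple zeta-star values, arXiv:2603.26399.

\bibitem{MT} A. McDonald and K. Taylor, Finite point configurations in products of thick Cantor sets and a robust nonlinear Newhouse gap lemma, arXiv preprint, 2021.

\bibitem{Mi} Y. Miwa, A thickness boundary and modular obstructions for two-set radial projections, arXiv:2609.03400.

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, \emph{Ann. of Math.} 154 (2001), 45--96.

\bibitem{NPS} F. Nazarov, Y. Peres and P. Shmerkin, Convolutions of Cantor measures without resonance, \emph{Israel J. Math.} 187 (2012), 93--116.

\bibitem{Ne} S. Newhouse, The abundance of wild hyperbolic sets and nonsmooth stable sets for diffeomorphisms, \emph{Publ. Math. IH\'ES} 50 (1979), 101--151.

\bibitem{Pa} J. Palis, Homoclinic orbits, hyperbolic dynamics and dimension of Cantor sets, \emph{Contemp. Math.} 58, Part III (1987), 203--216.

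\bibitem{PT} J. Palis and F. Takens, \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}, Cambridge University Press, 1993.

\bibitem{Sa} A. Sannami, An example of a regular Cantor set whose difference set is a Cantor set with positive measure, \emph{Hokkaido Math. J.} 21 (1992), 7--24.

\bibitem{Sc} H. P. Schlickewei, Linear equations in integers with bounded sum of digits, \emph{J. Number Theory} 35 (1990), 335--344.

\bibitem{SS} H. G. Senge and E. G. Straus, PV-numbers and sets of multiplicity, \emph{Period. Math. Hungar.} 3 (1973), 93--100.

\bibitem{ShS} P. Shmerkin and B. Solomyak, Absolute continuity of self-similar measures, their projections and convolutions, \emph{Trans. Amer. Math. Soc.} 368 (2016), 5125--5151.

\bibitem{So} B. Solomyak, On the measure of arithmetic sums of Cantor sets, \emph{Indag. Math.} 8 (1997), 133--141.

\bibitem{St} C. L. Stewart, On the representation of an integer in two different bases, \emph{J. Reine Angew. Math.} 319 (1980), 63--72.

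\bibitem{Ta} Y. Takahashi, Sums of two homogeneous Cantor sets, \emph{Trans. Amer. Math. Soc.} 372 (2019), 1817--1832.

\end{thebibliography}

\end{document}
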